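\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\Flat}{\operatorname{Flat}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{The roughness exponent of minimal cutsets\\ vanishes from dimension five on}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edges of $\Z^d$ receive i.i.d.\ capacities whose density is bounded below on an arbitrary interval $[a,b]\subset(0,\infty)$. We study the minimal cutset that spans a flat boundary of diameter $L$. The normal is a direction of curvature, as is the case at almost every boundary point of the Wulff crystal. We prove that the whole cutset stays within distance $L^{o(1)}$ of the hyperplane when $d\ge5$, and within distance $L^{(5-d)/4+o(1)}$ when $d\le4$. The disorder is not assumed to be weak. The same bounds hold for the cutset that separates a convex set from infinity. We deduce that the maximal flow has variance $L^{d-1-o(1)}$ when $d\ge 5$.
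\end{abstract}

\section{Introduction}

The max-flow min-cut theorem attaches two objects to a network: a number, the maximal flow, and a bottleneck, the minimal cutset. For $\Z^d$ with random capacities, the number is well understood at first order. Garet \cite{Garet} proved that the maximal flow from a large planar convex set to infinity is asymptotic to a deterministic boundary integral. He conjectured the same in every dimension, and Dembin \cite{Dembin} proved it.

Much less is known about the bottleneck. It is a random hypersurface, which is also the zero-temperature domain wall of an Ising ferromagnet with random couplings. The first question is how rough it is. A bump of height $k$ and width $\ell$ should cost about $(k/\ell)^2\ell^{d-1}$, while the disorder should offer a gain of at most about $\ell^{(d-1)/2}$. This predicts
\[
k\lesssim \ell^{(5-d)/4},
\]
and singles out $d=5$ as the dimension from which no disorder, however strong, can produce a positive roughness exponent \cite{HH,Fisher}.

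The obstacle to a proof is the first half of this computation. The cost of a slope is known only through a law of large numbers. Cutting and pasting at scale $\ell$ makes errors of order at least $\ell^{d-2}$, and these exceed the cost of the bump as soon as $k<\sqrt\ell$. In this article we measure the cost without cutting, by following the streamlines of the difference of two stationary flows. This leads to the predicted bound in every dimension, at every strength of the disorder, in all directions of curvature.

\section{Notation and results}

\subsection*{Flows and cutsets}

Let $d\ge2$, $m=d-1$ and $\Lambda_L=[-L,L]^d\cap\Z^d$. The nearest-neighbor edges of $\Z^d$ carry i.i.d.\ capacities $t_e$. We assume throughout that, for some $0<a<b<\infty$,
\begin{equation}\label{hyp}
\text{$t_e$ takes its values in $[a,b]$ and has a density bounded below on $[a,b]$.}
\end{equation}
The ratio $b/a$ is arbitrary. By (\ref{hyp}) we can write $t_e=g(\omega_e)$, where the \emph{environment} $\omega$ is a family of independent standard Gaussian variables, and $g$ is Lipschitz with $g'>0$ almost everywhere.

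A capacitive flow is an antisymmetric function $\sigma$ on oriented edges with $|\sigma(x,y)|\le t_{xy}$. For disjoint sets $X,Y$ of vertices, $t(X,Y)$ is the total capacity of the edges between $X$ and $Y$. The set of edges between $S$ and $S^c$ is denoted by $\partial S$.

Let $n$ be a unit vector and $\Lambda\subset\Z^d$ a finite set. Consider the sets $S$ that agree with $\{x\cdot n\le0\}$ outside $\Lambda$, and minimize the capacity of the edges of $\partial S$ that have an endpoint in $\Lambda$. We call $S(\Lambda,n)$ the almost surely unique minimizer and $\tau(\Lambda,n)$ the minimum. Thus $\tau(\Lambda,n)$ is the maximal flow through $\Lambda$ from the lower to the upper part of its boundary.

For a finite nonempty $A\subset\Z^d$, let $S(A,\infty)$ minimize $t(S,S^c)$ among the finite sets $S\supset A$. This minimum is the maximal flow from $A$ to infinity studied in \cite{Garet,Dembin}.

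\subsection*{Links with first passage percolation and with random interfaces}

The study of maximal flows as a higher-dimensional first passage percolation goes back to Kesten \cite{Kesten}. We use the following form of the law of large numbers, for which we refer to Rossignol and Th\'eret \cite{RT}. There is a norm $\nu$ on $\R^d$, the flow constant, with this property. Let $v$ be a unit vector, and let $\mathrm{Cyl}_L$ be the centered cylinder with axis $v$ and half-height $\sqrt L$, whose base is a cube of side $L$. Then
\begin{equation}\label{lln}
L^{-m}\,\E\,\tau(\mathrm{Cyl}_L\cap\Z^d,v)\longrightarrow\nu(v).
\end{equation}
The Wulff crystal is $\mathcal W=\{p\in\R^d:\ p\cdot v\le\nu(v)\text{ for all }v\}$.

We call a unit vector $n$ a \emph{direction of curvature} if $\mathcal W$ contains a Euclidean ball of positive radius that touches the supporting hyperplane $\{x\cdot n=\nu(n)\}$. This is the analogue for surfaces of the notion used by Newman and Piza \cite{NP}. Such directions exist for every capacity law. Any minimizer of $\nu$ on the unit sphere is one. By Alexandrov's theorem on second order differentiability (see \cite{Schneider}), so is the normal to $\mathcal W$ at almost every point of $\partial\mathcal W$.

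For $d=2$ cutsets are geodesics, and the exponent $3/4$ below is that of \cite{NP}. For $d\ge3$, Cerf and Th\'eret \cite{CT} describe minimal cutsets at the macroscopic scale. Finer results have been of two kinds.

The first kind is perturbative. After the work of Bovier and K\"ulske \cite{BK} on solid-on-solid interfaces, Bassan, Gilboa and Peled \cite{BGP} proved that the cutset has tight heights when $d\ge4$ and $n$ is a coordinate direction. They need a concentrated law, for instance $(b-a)/a\le c\sqrt d/\log d$ with $c$ small.

The second kind concerns other models. Dembin, Elboim, Hadas and Peled \cite{DEHP} proved the predicted upper bounds, and much more, for real-valued height functions with a quadratic energy. Their proof uses the invariance in law of the disorder under arbitrary vertical shifts of the columns. The lattice has no such symmetry.

\subsection*{Main results}

Set
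\[
\xi_d=\max\Bigl(\frac{5-d}4,\,0\Bigr),
\]
so that $\xi_3=1/2$, $\xi_4=1/4$, and $\xi_d=0$ for $d\ge5$.

\begin{thm}\label{main}
Assume (\ref{hyp}). Let $n$ be a direction of curvature and $\zeta>\xi_d$. There is $c>0$ such that, for large $L$, with probability at least $1-\exp(-L^c)$,
\[
\forall\Lambda\subset\Lambda_L\qquad \{x\in\Z^d: x\cdot n\le -L^\zeta\}\subset S(\Lambda,n)\subset\{x\in\Z^d: x\cdot n\le L^\zeta\}.
\]
\end{thm}

There is a companion statement for flows to infinity.

\begin{thm}\label{source}
Under the same assumptions, there is $c>0$ such that, for large $L$, with probability at least $1-\exp(-L^c)$, every nonempty $A\subset\Lambda_L$ satisfies
\[
\max_{x\in S(A,\infty)}x\cdot n\le\max_{x\in A}x\cdot n+L^\zeta .
\]
\end{thm}

For example, when $d\ge5$, the minimal cutset around $L\mathcal W$ goes at most $L^{o(1)}$ beyond the tangent hyperplane at $Lp$, for almost every $p\in\partial\mathcal W$.

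Dembin and Garban \cite{DG} expect that in high dimension the variance of $\tau$ has the order of the area. Theorem \ref{main} gives the corresponding exponent.

\begin{coro}\label{variance}
Under the same assumptions, for large $L$,
\[
L^{d-1-\zeta}\le\Var\tau(\Lambda_L,n)\le CL^{d-1}.
\]
In particular, $\Var\tau(\Lambda_L,n)=L^{d-1-o(1)}$ when $d\ge5$.
\end{coro}

Section \ref{prelim} sets up the framework. In Section \ref{framed} we show that a nearly optimal cutset is flat on average if it lies in a thin region that is independent of the environment. Section \ref{dust} goes the other way: from flatness on average it produces such a region. Section \ref{final} alternates these two steps over increasing scales and concludes. Section \ref{persp} lists what remains open.

\section{Preliminary results}\label{prelim}

Constants $C,c>0$ depend on $d$, on the law of the capacities and on $n$. They may change from line to line.

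\subsection{Stationary flows}

The flows of the next lemma play the role of the calibrations of periodic homogenization \cite{ChT}.

\begin{lemma}\label{flows}
For every $p\in\mathcal W$ there is a capacitive flow $\sigma_p$ on $\Z^d$, with zero divergence, which is a translation-covariant function of $\omega$ and satisfies $\E\sigma_p(0,e_i)=p_i$ for $1\le i\le d$.
\end{lemma}

\begin{proof}
Consider all the translation-invariant couplings of $\omega$ with a divergence-free capacitive flow $\sigma$. The means of these flows form a compact convex set $\mathcal W'$. We may replace $\sigma$ by $\E[\sigma\mid\omega]$, so it suffices to prove $\mathcal W\subset\mathcal W'$. For this we find, for each unit vector $v$, some $p\in\mathcal W'$ with $p\cdot v\ge\nu(v)$.

Let $f$ be a maximal flow in the cylinder of (\ref{lln}), and $\tau$ its value. At most $CL^{m-1/2}$ can pass through the lateral boundary. So the flux of $f$ through each section parallel to the base, at distance at least $2$ from the two ends, is at least $\tau-CL^{m-1/2}$. Integrating over the sections, we see that the average over the vertices $x$ of the cylinder of $\E\sum_i f(x,x+e_i)v_i$ is at least $\nu(v)-o(1)$. Look at $(\omega,f)$ from a uniformly chosen vertex, and take a weak limit as $L\to\infty$.
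\end{proof}

\subsection{Surfaces and their excess}

From now on $n$ is a fixed direction of curvature. Let $p$ and $\varrho>0$ be such that
\begin{equation}\label{ball}
p\cdot n=\nu(n),\qquad \overline B(p-\varrho n,\varrho)\subset\mathcal W .
\end{equation}
By symmetry we may assume $n_d=\max_i|n_i|$. We write $x=(x',x_d)$, call $h(x)=x\cdot n/n_d$ the height of $x$, and put $\bar\nu=\nu(n)/n_d$. Thus $h(e_d)=1$ and $|h(e_i)|\le1$.

Let $G_M=\{0,\dots,M-1\}^m\times\Z$. A \emph{cut} with floor $y\in\Z$ and thickness $H$ is a set $S\subset G_M$ that contains every vertex of height at most $y$, and none above the ceiling $y+H$. For a cut, $S^c$ and $\partial S$ are taken in $G_M$.

A \emph{surface} is a sequence of random pairs $(\omega,S)$, indexed by integers $M\to\infty$, where $S$ is a cut of $G_M$ whose floor and thickness are deterministic and do not depend on $M$. The cut may depend on additional randomness. Unless we say otherwise, $\omega$ is standard Gaussian and the floor is $0$. For random quantities $X=X_M$ we write
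\[
\av X=\lim_{M\to\infty}M^{-m}\,\E X_M ,
\]
passing to a subsequence whenever needed.

\emph{All other parameters stay fixed as $M\to\infty$.} So whatever happens within a bounded distance of the lateral boundary of $G_M$ contributes $O(M^{m-1})$ and disappears from $\av\cdot$. We use this without further comment. In particular, we translate cuts by bounded vectors, and trim or complete them near the lateral boundary.

The \emph{excess} of a surface is
\[
\exc(S)=\av{t(S,S^c)}-\bar\nu .
\]
The cost of confinement in a slab is
\[
D(H)=\limsup_{M\to\infty}M^{-m}\,\E\min\{t(S,S^c):\ S\text{ has floor $0$ and thickness }H\}-\bar\nu .
\]
So for any floor, the optimal cuts of thickness $H$ form a surface with excess at most $D(H)$. To measure flatness we define, for $z\in\Z^d$,
\[
\rho_S(z)=\av{\#\{y\notin S:\ y+z\in S\}},\qquad \|z\|_S=\rho_S(z)+\rho_S(-z).
\]
The function $\|\cdot\|_S$ is symmetric and subadditive, since it is the mean volume of $S\triangle(S+z)$ per column.

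\begin{lemma}\label{basic}
Let $S,S'$ be surfaces in the same environment.
\begin{enumerate}
\item[(i)] $\exc(S)=\bigl\langle\sum_{x\in S,\,y\notin S,\,x\sim y}(t_{xy}-\sigma_p(x,y))\bigr\rangle\ge0$.
\item[(ii)] $\exc(S\cap S')$ and $\exc(S\cup S')$ are at most $\exc(S)+\exc(S')$.
\item[(iii)] $\|z\|_S=2\rho_S(z)+h(z)\ge|h(z)|$. If $\exc(S)\le2$, then $\av{|\partial S|}\le C$ and $\|z\|_S\le C|z|_1$.
\item[(iv)] $D$ is nonnegative, nonincreasing, and tends to $0$ at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to lateral boundary terms, $\sum_y(\1_S(y)-\1_S(y+z))$ is the same for $S$ as for $\{h\le0\}$, where it equals $M^mh(z)+O(M^{m-1})$. Hence $\rho_S(-z)-\rho_S(z)=h(z)$, which gives the first part of (iii). The second part follows from $t_e\ge a$ and subadditivity.

As $\sigma_p$ has no divergence, its flux out of $S$ is also the same as out of $\{h\le0\}$. The mean flux per column is therefore $\sum_ip_ih(e_i)=\bar\nu$. This proves (i), and (ii) follows from (i) and the submodularity of $S\mapsto t(S,S^c)$.

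For the limit in (iv), tile the middle hyperplane of the slab with the bases of cylinders as in (\ref{lln}), with $\sqrt L=cH$, and glue their minimizers. The gluing costs $O(L^{m-1/2})$ per cylinder, and each column corresponds to an area $1/n_d$ of the hyperplane.
\end{proof}

\subsection{Changing the environment}

We recall Talagrand's transport inequality \cite{Tal}. If a law $\mu$ on $\R^N$ has relative entropy $K$ with respect to the standard Gaussian law, there is a coupling of the two under which the expected squared Euclidean distance is at most $2K$.

\begin{lemma}\label{transfer}
Let $\tilde\omega$ be a random vector whose law has relative entropy at most $K_0$ with respect to the standard Gaussian law. Let $F$ be a random variable on the same space that takes at most $e^{K_1}$ values. On an extension of the space, there is a standard Gaussian vector $\omega$, independent of $F$, with $\E|\omega-\tilde\omega|^2\le2(K_0+K_1)$.
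\end{lemma}

\begin{proof}
Apply the transport inequality to the law of $\tilde\omega$ given $F$. The mean relative entropy of this conditional law is that of the law of $\tilde\omega$ plus the mutual information of $\tilde\omega$ and $F$, and the latter is at most $K_1$.
\end{proof}

We apply this lemma to the finitely many edges of $G_M$ that meet the slab under consideration. On all other edges of $\Z^d$, both environments receive the same fresh Gaussian variables.

\section{Framed surfaces}\label{framed}

A surface $S$ is \emph{framed with width $w$} if there are random cuts $A\subset S\subset B$, with the same floor and thickness as $S$, such that $(A,B)$ is independent of $\omega$ and $\av{|B\setminus A|}\le w$. The frame may have any shape. We first show that it can be straightened at no cost.

\begin{lemma}\label{straight}
If $S$ is framed with width $w$, then $D(w+6)\le\exc(S)$.
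\end{lemma}

\begin{proof}
Let $\psi(x,\omega)=\P(x\in S\mid\omega)$. By independence, $\P(x\in A)\le\psi(x,\omega)\le\P(x\in B)$. Fix $M'$. Let $\mathcal T$ be the set of $z'\in\Z^m$ such that $G_{M'}\subset G_M+(z',0)$, so that $|\mathcal T|\sim M^m$. For $x\in G_{M'}$ put
\[
u(x)=\frac1{|\mathcal T|}\sum_{z\in\mathcal T\times\Z}\Bigl(1-\psi\bigl(x-z,\omega(\cdot+z)\bigr)-\1_{\{h(z)<0\}}\Bigr).
\]
Only finitely many terms are nonzero. Let $\bar a$ and $\bar b$ be the mean numbers, per column, of vertices of positive height in $A$ and in $B$. Then $\bar b-\bar a\le w$. For fixed $z'$, the sum over $z_d$ of $\1_{\{h(x-z)>0\}}-\1_{\{h(z)<0\}}$ is within $1$ of $h(x)$. So, for large $M$,
\[
h(x)-\bar b-2\le u(x)\le h(x)-\bar a+2 .
\]
Each set $\{u\le y\}$ is thus a cut of $G_{M'}$ with thickness $w+6$ and a deterministic floor.

We have $|\psi(x,\omega)-\psi(y,\omega)|\le\P(xy\in\partial S\mid\omega)$. Translation invariance then gives, for every $x$,
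\[
\sum_{i:\,x+e_i\in G_{M'}}\E\bigl[t_{x,x+e_i}|u(x+e_i)-u(x)|\bigr]\le|\mathcal T|^{-1}\E\,t(S,S^c).
\]
By the coarea formula,
\[
\int_0^Y\E\, t(\{u\le y\},\{u>y\})\,dy\le(Y+O(1))\,M'^m\,|\mathcal T|^{-1}\E\,t(S,S^c).
\]
Divide by $Y$, let $Y\to\infty$, and then let $M\to\infty$. The expected capacity of the optimal cut of thickness $w+6$ in $G_{M'}$ is at most $M'^m(\bar\nu+\exc(S))$, for every $M'$.
\end{proof}

For integers $\ell\ge k\ge1$ we set, leaving $k$ implicit,
\[
\eps_\ell=(k/\ell)^2,\qquad \Bx(\ell)=\{z\in\Z^d:\ |z'|_\infty\le\ell,\ |h(z)|\le k\}.
\]
The next proposition says that a slope $k/\ell$ costs an excess of order $\eps_\ell$, with no error term of order $1/\ell$. It is the only place where the ball in (\ref{ball}) is used.

\begin{prop}\label{stream}
If $S$ is framed with width $w$ and $\exc(S)\le2\eps_\ell$, then $\|z\|_S\le C(w+k)$ for every $z\in\Bx(\ell)$.
\end{prop}

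\begin{proof}
Put $\theta=k/\ell$ and $\kappa=C_1(w+k)$, where $C_1\ge4$ will be chosen large. Let $\mathcal G$ be the connected component of $0$ in $\{z\in\Z^d:\|z\|_S\le\kappa\}$. We first prove that
\begin{equation}\label{wide}
R_e:=\sup_{z\in\mathcal G}e\cdot z>2d\ell\qquad\text{for every unit vector }e\perp n .
\end{equation}
We may assume that $R_e$ is finite.

1. \emph{Streamlines.} By (\ref{ball}), the point $p'=p-\varrho\theta e-\varrho\theta^2n$ belongs to $\mathcal W$. Let $f=\sigma_p-\sigma_{p'}$. Given $\omega$, consider the Markov chain that jumps from $x$ to a neighbor $y$ with probability $P(x,y)=f(x,y)_+/(4db)$, and otherwise stays at $x$. Since $f$ has no divergence, the counting measure is invariant. Let $(Z_j)$ have the annealed law of the chain started at $0$. By stationarity and the invariance of the counting measure, each step has mean $(p-p')/(4db)$. Hence
\begin{equation}\label{drift}
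\E[e\cdot Z_T]\ge cT\theta,\qquad \E h(Z_T)\le CT\theta^2 .
\end{equation}

If $x\in S$ and $y\notin S$ are neighbors, then $f(y,x)\le t_{xy}-\sigma_p(x,y)$. Start one chain at each vertex, independently of $(S,A,B)$ given $\omega$, and run it for $T$ steps. By Lemma \ref{basic}(i), the mean number per column of jumps into $S$ is at most $CT\exc(S)\le CT\theta^2$.

2. \emph{Decomposition of the path.} Let $j_0=0$, and let $j_{i}$ be the first time $j>j_{i-1}$ with $\|Z_j-Z_{j_{i-1}}\|_S>\kappa$. Let $I$ be the number of $i\ge1$ with $j_i\le T$, and put $\Delta_i=Z_{j_i}-Z_{j_{i-1}}$. Define
\[
\phi(z)=\av{\#\{y\notin B:\ y+z\in A\}},\qquad\text{so that}\quad\rho_S(z)\le\phi(z)+w .
\]
A chain that goes from $B^c$ to $A$ must jump into $S$. The increments of each of our chains have the law of those of $Z$, and they are independent of $(A,B)$. Summing over the starting points gives
\[
\E\sum_{i\le I}\phi(\Delta_i)\le CT\theta^2 .
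\]
By Lemma \ref{basic}(iii), $\kappa<2\phi(\Delta_i)+2w+h(\Delta_i)$ for each $i\le I$, and $|h(Z_T-Z_{j_I})|\le\kappa$. Adding these inequalities and using (\ref{drift}), we obtain
\[
\tfrac12\kappa\,\E I\le CT\theta^2+\kappa .
\]
Each of the $I+1$ pieces of the path advances by at most $R_e+1$ in the direction $e$. So $cT\theta\le(R_e+1)(\E I+1)$. Letting $T\to\infty$ gives $R_e+1\ge c\kappa/\theta\ge cC_1\ell$. This proves (\ref{wide}) if $C_1$ is large.

3. \emph{From wide sets to boxes.} Let $\pi$ be the orthogonal projection on $n^\perp$. By (\ref{wide}) and compactness, we can find finitely many lattice paths in $\mathcal G$, starting at $0$, whose projections form a symmetric polygonal set $\Gamma$ with convex hull containing the ball of radius $2d\ell$ of $n^\perp$.

Choose $v_1,\dots,v_m\in\Gamma$ with maximal determinant. By Cramer's rule, every point of the convex hull of $\Gamma$ has coordinates in $[-1,1]$ in this basis. Let $\gamma_i:[0,1]\to\Gamma$ be a path from $0$ to $v_i$. The map $(s_i)\mapsto\sum_i\gamma_i(s_i)$ induces a map from $(\R/\Z)^m$ to the torus $n^\perp/\sum_i\Z v_i$. This map is homotopic to the homeomorphism $(s_i)\mapsto\sum_is_iv_i$, so it is onto.

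Let $z\in\Bx(\ell)$. Then $|\pi z|\le2d\ell$, and therefore
\[
\pi z=\sum_i\gamma_i(s_i)+\sum_ia_iv_i,\qquad a_i\in\Z,\quad|a_i|\le m+1 .
\]
It follows that $z$ is the sum of at most $m(m+2)$ elements of $\mathcal G$ and of a vector $z_0$ with $|\pi z_0|\le C$. Since $|h|\le\kappa$ on $\mathcal G$, we have $|h(z_0)|\le C\kappa$, and so $|z_0|_1\le C\kappa$. Subadditivity and Lemma \ref{basic}(iii) give $\|z\|_S\le C\kappa$.
\end{proof}

\section{Construction of frames}\label{dust}

Fix $\alpha>1$ with $\alpha(4-m)<4$. When $d\ge5$, every $\alpha>1$ is allowed. With $\gamma=\min(m/2,\,2-2\alpha+\alpha m/2)>0$ we have
\begin{equation}\label{margin}
\ell^{-m/2}\le k^{-\gamma}\eps_\ell\qquad\text{for }k\le\ell\le k^\alpha .
\end{equation}
This is the comparison of gain and cost made in the Introduction. Fix also $0<\delta<\gamma/4$ and $C_*\ge1$. From now on constants may depend on $\alpha,\delta,C_*$. The numbers $k,\ell,r$ are powers of $2$, the number $k$ is large, and
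\[
k^{1+\delta}\le H\le C_*k^{1+\delta},\qquad J=\lfloor\log^2k\rfloor .
\]

For $R\ge k$, we write $\Flat(R,H,K)$ for the following statement.
\begin{quote}
For each power of two $\ell\in[k,R]$, every surface $S$ with thickness at most $H$ and $\exc(S)\le\eps_\ell$ satisfies $\|z\|_S\le K$ for all $z\in\Bx(\ell)$.
\end{quote}
We always take $K\ge k$.

A cut $S$ is \emph{$\lambda$-stable} if, for every finite $T\subset S$ lying above the floor,
\begin{equation}\label{stab}
t(T,S^c)\le t(T,S\setminus T)+\lambda|T| .
\end{equation}
This means that removing $T$ saves at most $\lambda|T|$. The cut is \emph{$\lambda$-minimal} if, in addition, adding a set $T$ below the ceiling saves at most $\lambda|T|$. Put $c_1=\min(1,a/4)$.

\begin{prop}\label{frame}
Let $k\le r\le k^\alpha$, and suppose that
\begin{equation}\label{cond}
\Flat(r,3H,K),\qquad D(k)\le\eps_r/8,\qquad\lambda k\le c_1 .
\end{equation}
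If $r>k$, suppose also that $\lambda H\le\eps_r/8$. Let $S$ be a $\lambda$-minimal surface with thickness $H$ and $\exc(S)\le\eps_r$. Then there is a surface $S'$, whose cuts have the same law as those of $S$, which is framed with width $K\log^Ck$ and satisfies
\[
\exc(S')\le\exc(S)+Ck^{\delta/2}r^{-m/2}.
\]
\end{prop}

The frame will be made of boxes of width $r$ and height $k$. The hypothesis $\Flat$ tells us that most of these boxes are almost full or almost empty. This is not enough. A box that is almost empty may contain a little dust, and the streamlines of Section \ref{framed} could occupy so small a volume that they see nothing else. We need boxes that are exactly empty, and we proceed in three steps.
\begin{enumerate}
\item Stability forces the dust to come in grains of size at least $k$.
\item The union of many translated copies of a stable surface has small excess.
\item If many boxes contained dust, this union would contain so much of it that it would violate $\Flat$ at the scale of the grains.
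\end{enumerate}

An \emph{$\ell$-cell} is a set $\{x:\ x'\in\ell j+[0,\ell)^m,\ ik<h(x)\le(i+1)k\}$, with $j\in\Z^m$ and $i\in\Z$. It has $\ell^mk$ vertices. For a cell $Q$, let $Q^j$ be the union of the $(2j+1)^d$ cells of the same size centered at $Q$. The first step is the classical density estimate for minimal surfaces; see \cite{DG} for a related lattice statement.

\begin{lemma}\label{density}
Suppose that $x\in S$, that $\lambda j\le c_1$, and that (\ref{stab}) holds for all $T\subset S\cap(x+\Lambda_j)$. Then $|S\cap(x+\Lambda_j)|\ge cj^d$.
\end{lemma}

\begin{proof}
Let $T_i=S\cap(x+\Lambda_i)$. For $i<j$, the isoperimetric inequality and (\ref{stab}) give
\[
a|T_i|^{1-1/d}\le t(T_i,S^c)+t(T_i,S\setminus T_i)\le2b(|T_{i+1}|-|T_i|)+\lambda|T_i| .
\]
Moreover $\lambda|T_i|\le2\lambda j|T_i|^{1-1/d}\le\frac a2|T_i|^{1-1/d}$. Hence $|T_{i+1}|^{1/d}-|T_i|^{1/d}\ge c$.
\end{proof}

Take $j=\lfloor k/d\rfloor$. We obtain a constant $0<c_0\le2^{-m-2}$ with the following property. Call a cell $Q$ \emph{heavy} if $|S\cap Q|\ge c_0|Q|$. If $S$ is $\lambda$-stable and $\lambda k\le c_1$, then, away from the floor,
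\begin{equation}\label{heavy}
\text{for each $k$-cell $q$ that meets $S$, the set $q^1$ contains a heavy $k$-cell.}
\end{equation}

We turn to the second step. Unions of translates are a standard tool in periodic media \cite{CdlL}. Here each copy comes with its own environment, and the point is that the errors add up in square.

\begin{lemma}\label{union}
Let $V$ be a surface that is a function of $\omega$, with $\exc(V)\le1$. Let $(\omega^i,S_i)_{1\le i\le N}$ be exchangeable given $\omega$. Suppose that $S_i$ satisfies (\ref{stab}) in the environment $\omega^i$ for all $T\subset S_i\setminus V$, up to an additive $O(M^{m-1})$. Put $U=V\cup S_1\cup\dots\cup S_N$ and
\[
\eta^2=\log(eN)\sum_{i}\av{|\omega^i-\omega|^2}.
\]
If $\eta\le1$ and $\lambda\av{|U\setminus V|}\le1$, then $\exc(U)\le\exc(V)+\lambda\av{|U\setminus V|}+C\eta$.
\end{lemma}

\begin{proof}
Let $U_0=V$, $U_i=U_{i-1}\cup S_i$ and $T_i=S_i\setminus U_{i-1}$. Let $E_i^+$ be the number of edges between $T_i$ and $U_i^c$, and $E_i^-$ the number between $T_i$ and $U_{i-1}$. We have $U_i^c\subset S_i^c$ and $S_i\setminus T_i\subset U_{i-1}$. So (\ref{stab}) shows that, in the environment $\omega^i$, passing from $U_{i-1}$ to $U_i$ increases the capacity by at most $\lambda|T_i|$. Since $g$ is Lipschitz, in the environment $\omega$ we get
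\begin{equation}\label{step}
t(U_i,U_i^c)-t(U_{i-1},U_{i-1}^c)\le\lambda|T_i|+C|\omega^i-\omega|\,(E_i^++E_i^-)^{1/2}+O(M^{m-1}).
\end{equation}

Let $s=\max_{0\le i\le N}\av{|\partial U_i|}$. The number $E_i^+$ counts the edges of $\partial U_i$ whose inner endpoint belongs to $S_i$ and to none of $V,S_1,\dots,S_{i-1}$. By exchangeability, $\av{E_i^+}\le s/i$. Moreover $\sum_iE_i^-\le|\partial V|+\sum_iE_i^+$, because $|\partial U_N|\ge0$. Therefore
\[
\sum_i\av{E_i^++E_i^-}\le3s\log(eN).
\]
Summing (\ref{step}) and applying the Cauchy--Schwarz inequality, we find that, for every $i$,
\[
\exc(U_i)\le\exc(V)+\lambda\av{|U\setminus V|}+C\eta\sqrt s .
\]
In particular $as\le\bar\nu+2+C\sqrt s$, so that $s\le C$.
\end{proof}

Call an $r$-cell $Q$ \emph{dusty} if it lies below height $H$, meets $S$, and satisfies $|S\cap Q^J|<c_0|Q|$. We state the third step in a form that also allows us to condition on rare events.

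\begin{lemma}\label{nodust}
Let $k\le r\le k^\alpha$ and assume (\ref{cond}). Let $S$ be a $\lambda$-stable surface of any thickness $H'\ge1$, in an environment $\tilde\omega$ whose relative entropy with respect to the standard Gaussian law is at most $M^mk^\delta r^{-m}$. If $r>k$, assume that $\lambda H'\le\eps_r/8$. Then
\[
\av{\text{total volume of the dusty cells}}\le K\log^Ck .
\]
\end{lemma}

\begin{proof}
We discard the cells below height $5Jk$, since those that are dusty contribute at most $5Jk$.

1. \emph{The grains.} Let $Q$ be dusty. No $r$-cell of $Q^J$ is heavy. If $r=k$, this contradicts (\ref{heavy}) and there is nothing to prove. Otherwise, call \emph{grain} a heavy $\ell$-cell of $Q^J$, with $k\le\ell<r$, that is maximal for inclusion among such cells. The density of $S$ in a grain lies between $c_0$ and $2^mc_0\le1/4$.

We have $1\le|S\cap Q^j|\le k^C$ for $0\le j\le J$. Hence there are $j\le J-3$ and a power of two $v$ such that
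\begin{equation}\label{double}
v\le|S\cap Q^j|\le|S\cap Q^{j+3}|\le4v .
\end{equation}
By (\ref{heavy}), the grains in $Q^{j+1}$ have total volume at least $3^{-d}v$. So, for some $\ell$, the grains of $Q^{j+1}$ that are $\ell$-cells have total volume at least $cv/\log k$. Let $\mathcal L(Q)$ be the list of these grains. By (\ref{double}),
\begin{equation}\label{list}
1\le\#\mathcal L(Q)\le Cv/(\ell^mk).
\end{equation}

Choose such a triple $(j,v,\ell)$ for each dusty cell by a deterministic rule, and call it the type of the cell. There are at most $\log^Ck$ types. Fix one that can occur, and let $X$ be the total volume of the dusty cells of this type. It suffices to prove that $\av X\le CK\log k$.

2. \emph{The copies.} Let $F$ record the dusty cells $Q$ of the chosen type, together with their lists $\mathcal L(Q)$. There are at most $CM^mk^\delta r^{-m}$ cells to consider. By (\ref{list}), the logarithm of the number of values of $F$ is at most
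\[
K_1=CM^m k^\delta r^{-m}\,\frac{v}{\ell^mk}\,\log k ,
\]
and $K_1$ also dominates the relative entropy of $\tilde\omega$. Lemma \ref{transfer} provides a standard Gaussian $\omega$, independent of $F$, with $\E|\omega-\tilde\omega|^2\le4K_1$. Let $\mathcal K(\omega,F)$ be the conditional law of $(\tilde\omega,S)$ given $(\omega,F)$. Put
\[
\mathcal B=\{z:\ |z'|_\infty\le(j+2)r,\ |h(z)|\le(j+2)k\},\qquad
N=\Bigl\lceil\frac{c_0|\mathcal B|}{16\cdot3^d\,v}\Bigr\rceil .
\]

Draw $z_1,\dots,z_N$ uniformly in $\mathcal B$, independently of each other and of $(\omega,F)$. Then, independently for each $i$, draw a pair with law $\mathcal K(\omega(\cdot+z_i),F)$ and translate it by $z_i$. Call the result $(\omega^i,S_i)$. Given $F$ and $z_i$, this pair is distributed as the translate by $z_i$ of $(\tilde\omega,S)$ conditioned on $F$. In particular, all copies have the grains listed in $F$, up to translation.

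Let $V$ and $V'$ be the optimal cuts of thickness $k$ in the environment $\omega$, with floors $Jk$ and $\lceil2H\rceil$. The floor of $V$ is above those of the $S_i$, so we can apply Lemma \ref{union}. Since $N\le CJ^dr^mk/v$, we have
\[
\eta^2\le k^\delta\ell^{-m}\log^Ck,\qquad\lambda\av{|U\setminus V|}\le\lambda(H'+1)\le\eps_r/4 .
\]
The surface $U'=U\cap V'$ has thickness at most $3H$. By Lemma \ref{basic}(ii) and (\ref{margin}),
\[
\exc(U')\le2D(k)+\eps_r/4+C\eta\le\eps_\ell .
\]
Thus $\Flat(r,3H,K)$ gives
\begin{equation}\label{upper}
\sum_{z\in\Bx(\ell)}\rho_{U'}(z)\le C\ell^mk\,K .
\end{equation}

3. \emph{The union is rough.} Condition on $F$. Fix a recorded cell $Q$, a grain $q\in\mathcal L(Q)$ and an index $i$. In $Q^1$, the set $U'$ coincides with $S_i\cup U^{(i)}$, where $U^{(i)}=\bigcup_{i'\ne i}S_{i'}$. Since $Q^1-\mathcal B\subset Q^{j+3}$, (\ref{double}) gives
\[
\E\bigl[|U^{(i)}\cap Q^1|\bigm|F\bigr]\le(N-1)\,|Q^1|\,\frac{4v}{|\mathcal B|}\le\frac{c_0}4|Q| .
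\]

Let $\mathcal Z$ be the set of the $|Q|$ translations that send a fixed vertex of $q$ into $Q$. We have $\mathcal Z\subset\mathcal B$, and $q+z\subset Q^1$ for $z\in\mathcal Z$. The vector $z_i$ is independent of $(F,U^{(i)})$. So, given $F$ and the event $z_i\in\mathcal Z$, the mean density of $U^{(i)}$ in $q+z_i$ is at most $c_0/4$. By Markov's inequality, the event
\[
z_i\in\mathcal Z,\qquad|U^{(i)}\cap(q+z_i)|\le c_0|q|/2
\]
has conditional probability at least $|Q|/(2|\mathcal B|)$ given $F$.

On this event, $q+z_i$ contains at least $c_0|q|/2$ vertices $x$ that belong to $S_i$ and to no other copy. It also contains at least $|q|/2$ vertices $y\notin U'$. Each such pair satisfies $x\in U'$ and $x-y\in\Bx(\ell)$. The vertex $x$ determines $i$ and $q$, and it determines $Q$ up to $3^d$ choices. Summing over $i$, $q$ and $Q$, we get
\[
\sum_{z\in\Bx(\ell)}\rho_{U'}(z)\ \ge\ c\,\av X\,\frac N{|\mathcal B|}\cdot\frac v{\log k}\cdot\ell^mk\ \ge\ c\,\av X\,\frac{\ell^mk}{\log k}.
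\]
Comparison with (\ref{upper}) gives $\av X\le CK\log k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{frame}]
Call an $r$-cell \emph{mixed} if it meets both $S$ and $S^c$. We claim that the mixed cells have mean volume at most $K\log^Ck$ per column. The layer of cells that meets the ceiling contributes at most $k$. The other mixed cells $Q$ are of three kinds.

If $|S\cap Q^J|<c_0|Q|$, then $Q$ is dusty, and Lemma \ref{nodust} applies.

If $|Q^J\setminus S|<c_0|Q|$, we use the mirror image of that lemma. Its proof is the same after exchanging $S$ with $S^c$, floors with ceilings, and unions with intersections.

Otherwise $Q^J$ contains at least $c_0^2|Q|^2$ pairs $x\in S$, $y\notin S$. A pair arises from at most $(2J+1)^d$ cells. The difference $x-y$ takes at most $CJ^d|Q|$ values. Each value is a sum of at most $CJ$ elements of $\Bx(r)$, so $\|x-y\|_S\le CJK$ by $\Flat(r,3H,K)$. The cells of this kind therefore have mean volume at most $CJ^{2d+1}K$. This proves the claim.

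Let $F$ record whether each $r$-cell is full, empty or mixed. It takes at most $\exp(CM^mk^\delta r^{-m})$ values. It determines cuts $A\subset S\subset B$ such that $B\setminus A$ is contained in the mixed cells. Call $\tilde\omega$ the environment of $S$. Lemma \ref{transfer} gives a standard Gaussian $\omega$, independent of $F$, with $\av{|\omega-\tilde\omega|^2}\le Ck^\delta r^{-m}$. Let $S'$ be the cut $S$ in the environment $\omega$. It is framed by $(A,B)$. Its capacity has changed by at most $C|\omega-\tilde\omega|\,|\partial S|^{1/2}$. As $\av{|\partial S|}\le C$, the Cauchy--Schwarz inequality gives the bound on the excess.
\end{proof}

\section{Final proofs}\label{final}

\subsection{Induction on the scale}

\begin{prop}\label{allscales}
Let $k\le R\le k^\alpha$. If $D(k)\le(k/R)^2/8$, then $\Flat(R,H,k\log^Ck)$ holds.
\end{prop}

\begin{proof}
Let $R_i=\min(R,k^{1+i\delta})$. We prove by induction on $i$ that, for every choice of $C_*$, the statement $\Flat(R_i,H,k\log^Ck)$ holds for large $k$. At most $\alpha/\delta+1$ steps are needed. The case $i=0$ follows from Lemma \ref{basic}(iii).

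Let $k\le\ell\le R_{i+1}$, and let $S$ have thickness $H$ and excess at most $\eps_\ell$. Put $\lambda=c_1\eps_\ell/k$. Let $S_1$ minimize $t(S_1,S_1^c)+\lambda|S\triangle S_1|$ among the cuts with the same floor and thickness as $S$. Then $S_1$ is $\lambda$-minimal, and
\[
\exc(S_1)+\lambda\av{|S\triangle S_1|}\le\exc(S)\le\eps_\ell .
\]
Excesses are nonnegative, so $\av{|S\triangle S_1|}\le k/c_1$.

Let $r$ be the largest power of two not exceeding $\max(k,\ell k^{-\delta})$. Then $r\le R_i$ and $\eps_\ell\le\eps_r\le4k^{2\delta}\eps_\ell$. If $r>k$, then $\eps_\ell\le k^{-2\delta}\eps_r$, so that $\lambda H\le C_*k^{-\delta}\eps_r\le\eps_r/8$. By the induction hypothesis for $3C_*$, Proposition \ref{frame} applies to $S_1$. It gives a surface $S_1'$, framed with width $k\log^Ck$, and by (\ref{margin}),
\[
\exc(S_1')\le\eps_\ell+Ck^{\delta/2-\gamma}\eps_r\le2\eps_\ell .
\]
Proposition \ref{stream} now yields, for $z\in\Bx(\ell)$,
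\[
\|z\|_S\le\|z\|_{S_1'}+2k/c_1\le k\log^Ck .\qedhere
\]
\end{proof}

The hypothesis on $D(k)$ improves itself.

\begin{prop}\label{rate}
Let $\beta_*=2m/(4-m)$ if $d\le4$, and $\beta_*=\infty$ if $d\ge5$. Then $D(H)=O(H^{-\beta})$ as $H\to\infty$, for every $\beta<\beta_*$.
\end{prop}

\begin{proof}
Let $\bar\beta\ge0$ be the supremum of the exponents $\beta$ for which the bound holds, and suppose that $\bar\beta<\beta_*$. Then $\alpha_0=1+\bar\beta/2$ satisfies $\alpha_0(4-m)<4$. Take an admissible $\alpha>\alpha_0$ and a small $\delta$. Let $r$ be the largest power of two not exceeding $\max(k,k^{\alpha_0-\delta})$. Then $D(k)\le\eps_r/8$ for large $k$. This follows from the definition of $\bar\beta$ if $\alpha_0-\delta>1$, and from Lemma \ref{basic}(iv) otherwise.

The optimal cuts of thickness $k^{1+\delta}$ form a $0$-minimal surface with excess at most $D(k^{1+\delta})\le\eps_r$. We apply to it Proposition \ref{frame}, whose hypothesis $\Flat$ is provided by Proposition \ref{allscales}. Then Lemma \ref{straight} gives
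\[
D(k\log^Ck)\le D(k^{1+\delta})+Ck^{-\beta'},\qquad\beta'=\frac{m(\alpha_0-\delta)-\delta}2>0 .
\]
Take $k=2^j$ and $H_j=2^{j(1+\delta)}$. For large $j$ we obtain $D(H_{j-1})\le D(H_j)+C2^{-j\beta'}$. Since $D$ tends to $0$, summation gives $D(H_{j-1})\le C2^{-j\beta'}$. Thus $\bar\beta\ge\beta'/(1+\delta)$. Letting $\delta\to0$, we find $\bar\beta\ge m\alpha_0/2$, that is, $(4-m)\bar\beta\ge2m$. This contradicts $\bar\beta<\beta_*$.
\end{proof}

\subsection{Proof of the theorems}

Let $\mathbb H=\{x\in\Z^d:h(x)\le0\}$. Say that a set $S\subset\Z^d$ is \emph{stable} if (\ref{stab}) holds with $\lambda=0$ for every finite $T\subset S\setminus\mathbb H$. For a fixed $T$, inequality (\ref{stab}) is preserved when $S$ grows. So $S\cup\mathbb H$ is stable whenever $S$ is.

A \emph{bump} is a finite set $T\subset\mathbb H^c$ such that $\mathbb H\cup T$ is stable. Let $\mathcal A(L,y)$ be the event that some bump contained in $[-L,L]^m\times\Z$ has a vertex of height larger than $y$. Both theorems follow from the next estimate.

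\begin{prop}\label{bumps}
For every $\zeta>\xi_d$ there is $c>0$ such that $\P(\mathcal A(L,L^\zeta))\le\exp(-L^c)$ for large $L$.
\end{prop}

\begin{proof}
Choose $\alpha>1$ with $\alpha(4-m)<4$ and $1/\alpha<\zeta$. Choose $\delta$ so small that $(1+\delta)/(\alpha-\delta)<\zeta$. Let $k$ be the smallest power of two with $k^{\alpha-\delta}\ge L$, and $r$ the largest power of two not exceeding $k^\alpha$. Put $H=k^{1+\delta}$. For large $L$ we have $H\le L^\zeta$ and $r\ge Lk^\delta/2$. Since $2(\alpha-1)<\beta_*$, Propositions \ref{rate} and \ref{allscales} show that (\ref{cond}) holds with $\lambda=0$ and $K=k\log^Ck$.

Apply (\ref{stab}) to a connected component of a bump in $[-L,L]^m\times\Z$. We see that the component is adjacent to $\mathbb H$ and has at most $CL^m$ boundary edges. So its height is bounded by a deterministic function of $L$. Hence $\mathcal A(L,H)$ depends on finitely many edges, all within $[-L-1,L+1]^m\times\Z$.

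Suppose that $\P(\mathcal A(L,H))\ge\exp(-k^\delta)$. For each stack of $r$-cells contained in $G_M$, choose $z$ with $z'$ at the center of the stack and $-1<h(z)\le0$. The translates of $\mathcal A(L,H)$ by these vectors are independent. Let $\tilde\omega$ be the environment conditioned on all of them. Its relative entropy is at most $M^mr^{-m}k^\delta$. Let $S$ be the union of $\mathbb H\cap G_M$ and of one translated bump in each stack, chosen so as to realize the event. These bumps are not adjacent to each other, so $S$ is a $0$-stable surface.

Every $r$-cell $Q$ lying between the heights $Jk$ and $H-1$ meets $S$, and
\[
|S\cap Q^J|\le(2J+1)^d(2L+1)^mk<c_0r^mk .
\]
All these cells are dusty, and their volume per column is at least $H/2$. This contradicts Lemma \ref{nodust} for large $k$. Therefore $\P(\mathcal A(L,L^\zeta))\le\P(\mathcal A(L,H))<\exp(-k^\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
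Let $S=S(\Lambda,n)$. Any $T\subset S\setminus\mathbb H$ lies in $\Lambda$, so $S\setminus T$ is a competitor. Hence $S$ is stable, and $S\setminus\mathbb H$ is a bump contained in $\Lambda_L$. Since $x\cdot n=n_dh(x)$, the second inclusion holds for all $\Lambda\subset\Lambda_L$ outside the event $\mathcal A(L,L^\zeta)$. In the same way, $-S^c$ is stable in the environment reflected through the origin, which has the same law. This gives the first inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{source}]
Let $S=S(A,\infty)$. Comparison with $\Lambda_L$ gives $|\partial S|\le CL^m$, and so $|S|\le CL^d$. Inequality (\ref{stab}) holds with $\lambda=0$ for every $T\subset S\setminus A$. Lemma \ref{density} then shows that $S\subset\Lambda_{CL}$.

Let $y=\lceil\max_Ah\rceil$. After translation by $-ye_d$, the part of $S$ above height $y$ is a bump. We conclude by Proposition \ref{bumps}, applied with an exponent in $(\xi_d,\zeta)$, and a union bound over the $O(L)$ possible values of $y$.
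\end{proof}

\subsection{Proof of the corollary}

\begin{proof}[Proof of Corollary \ref{variance}]
Let $\tau=\tau(\Lambda_L,n)$, and let $\mathcal C$ be the minimal cutset. We have $cL^m\le|\mathcal C|\le CL^m$ and, almost surely, $\partial\tau/\partial\omega_e=g'(\omega_e)\1_{\{e\in\mathcal C\}}$. The upper bound is the Gaussian Poincar\'e inequality.

For the lower bound we follow the method of Wehr and Aizenman \cite{WA}. Call two edges adjacent when their dual plaquettes intersect. Every connected component of $\mathcal C$ is adjacent to an edge of $\partial\mathbb H$ lying outside $\Lambda_L$. Indeed, otherwise it would be the boundary of a subset of $\Lambda_L$, and flipping this subset would decrease the capacity. So the components of $\mathcal C$ are rooted in a fixed set of $O(L^{m-1})$ edges. The usual count of lattice animals leaves at most $e^{CL^m}$ possibilities for $\mathcal C$.

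Choose $s>0$ such that $\P(g'(\omega_e)\le s)$ is small enough. A union bound shows that, with probability tending to one, at least half of the edges of $\mathcal C$ satisfy $g'(\omega_e)>s$.

Let $\xi_d<\zeta'<\zeta$. Let $\mathcal E$ be the set of edges that meet $\Lambda_L$ and lie within distance $L^{\zeta'}+1$ of $n^\perp$. Then $|\mathcal E|\le CL^{m+\zeta'}$, and by Theorem \ref{main}, $\mathcal C\subset\mathcal E$ with probability tending to one. Bessel's inequality, Gaussian integration by parts and the Cauchy--Schwarz inequality give
\[
\Var\tau\ge\sum_{e\in\mathcal E}\bigl(\E[\omega_e\tau]\bigr)^2\ge\frac1{|\mathcal E|}\Bigl(\E\sum_{e\in\mathcal C\cap\mathcal E}g'(\omega_e)\Bigr)^2\ge cL^{m-\zeta'} .\qedhere
\]
\end{proof}

\section{Perspectives}\label{persp}

For $d\ge5$ our results determine the roughness exponent and the variance exponent in every direction of curvature. For $d=3$ and $d=4$, the bounds $1/2$ and $1/4$ agree with those of \cite{DEHP} for the quadratic model. They are not expected to be sharp: the predicted values quoted there are about $0.41$ and $0.22$.

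Three restrictions remain. First, directions of curvature account for almost all of the boundary of $\mathcal W$, but we have not proved that a prescribed direction, such as a coordinate axis, is one of them. Second, the proof of the theorems needs the capacities to be a Lipschitz image of a Gaussian variable with values in $[a,b]$. It does not cover Bernoulli capacities. Third, each passage from one scale to the next loses a power of a logarithm, so we obtain $L^{o(1)}$ and not a bounded height. In view of \cite{HH,Fisher,DEHP}, one expects the following.

\begin{conj}
Assume (\ref{hyp}), let $d\ge6$, and let $n$ be a direction of curvature. Then the distance from the origin to $\partial S(\Lambda_L,n)$ is tight as $L\to\infty$.
\end{conj}

This would give nonconstant ground states for the disordered ferromagnet without the weak disorder assumption of \cite{BGP}.

\end{document}
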